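\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\claim}[2]{\begin{description}\item[#1)]\hspace{5mm}$\displaystyle #2$\end{description}}

\begin{document}

\begin{center}
{\large\bf An $O(1/d)$ Bound on the Fluctuation Exponent\\ of Directed Polymers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the linear stochastic evolution on $\R^d$ which describes a Gaussian random walk in a Gaussian environment with a finite range of correlation. We prove that the logarithm of the total population at time $t$ has fluctuations of order at most $t^{C/d}$, where $C$ is a universal constant. The bound holds at every temperature, and uniformly over the initial state. It follows that a population started from one point is carried by a ball of radius of order $t^{(1+C/d)/2}$. The decay $1/d$ is the one predicted for the Kardar--Parisi--Zhang growth exponent by Wolf and Kert\'esz and by Kim and Kosterlitz. The proof rests on a localization estimate for two replicas in an environment biased by a small power of the total population.
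\end{abstract}

{\small\noindent AMS 2020 subject classification: Primary 60K37; secondary 60K35, 82B44, 82D60.\\
Key words and phrases: linear stochastic evolutions, directed polymers, fluctuation exponent, localization, high dimension.}

\tableofcontents

\section{Introduction}

Throughout, $\N^*=\{1,2,\dots\}$ and $|x|$ is the Euclidean norm of $x\in\R^d$. Time intervals consist of integers: $(a,b]=\{a+1,\dots,b\}$ has length $|(a,b]|=b-a$ and midpoint $(a+b)/2$. For $J=(s,t]\subset I=(a,b]$ we put ${\rm dist}(J,\partial I)=\min(s-a,b-t)$. The expectation of $X$ under a measure $P$ is denoted by $P[X]$, and that of $X{\bf 1}_E$ by $P[X:E]$. The letters $C,c,C_0,C_1,\dots$ are reserved for {\it universal} positive constants, which in particular do not depend on $d$. The letter $A$ denotes a constant which may depend on the model. The values of $C$, $c$ and $A$ may change from line to line.

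\subsection{The Gaussian directed polymer}

Let us first state the result in its simplest setting. Let $\eta_t=(\eta_t(x))_{x\in\R^d}$, $t\in\N^*$, be i.i.d.\ continuous centered Gaussian fields under $P$, such that
\begin{equation}\label{V}
P[\eta_t(x)\eta_t(y)]=V(x-y)\ge0,\qquad V(x)=0\ \text{ if }|x|>r_V,
\end{equation}
for some $r_V<\infty$. Let $g$ be the standard Gaussian density on $\R^d$, and let $\beta\ge0$. Starting from $N_0=\delta_0$, we define random measures by
\begin{equation}\label{lse}
N_t(dy)=e^{\beta\eta_t(y)}\Big(\int N_{t-1}(dx)\,g(y-x)\Big)dy,\qquad t\in\N^*.
\end{equation}
The total population $|N_t|=N_t(\R^d)$ is the partition function of a directed polymer at inverse temperature $\beta$. The normalized population $\rho_t=N_t/|N_t|$ is the law of its endpoint. The evolution (\ref{lse}) is a continuous-space version of the linear stochastic evolutions of N.~Yoshida \cite{Yo08,Yo10}. This form of the polymer was used by M.~Petermann \cite{Pe00} and O.~Mejane \cite{Me04} to study its exponents.

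\begin{theorem}\label{T1}
There is a universal constant $C_0$ such that the following holds with
\begin{equation}\label{chi}
\chi_d=\min\Big(\frac12,\ \frac{C_0}{d}\Big).
\end{equation}
For every $d\ge1$, $\beta\ge0$ and $V$ as above, there are $\psi\in\R$ and $A<\infty$ such that, for all $t\in\N^*$ and $u\ge0$:
\begin{description}
\item[a)] ${\rm var}(\ln|N_t|)\le A\,t^{2\chi_d}$.
\item[b)] $0\le\psi t-P[\ln|N_t|]\le A\,t^{\chi_d}\ln(1+t)$. Moreover, $\ln|N_t|=\psi t+O(t^{\chi_d}\ln t)$ a.s.\ as $t\to\infty$.
\item[c)] $P\big[\rho_t\big(|x|\ge u\,t^{(1+\chi_d)/2}\big)\big]\le A\exp(-u^2/A)$.
\end{description}
\end{theorem}

Thus the fluctuation exponent is $O(1/d)$ and the wandering exponent is at most $\frac12+O(1/d)$, however strong the disorder is. We deduce Theorem \ref{T1} in section \ref{results} from a concentration inequality which is uniform over all boundary data.

\subsection{The evolution with boundary data}

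The proof passes from long time intervals to short ones by conditioning on the environment. We therefore need a class of models which is stable under this operation.

A {\it system} on $I=(a,b]$ is a measure on paths $S=(S_a,\dots,S_b)$ in $\R^d$ of the form
\[
\Lambda(dS)=\prod_{k\in I}g(S_k-S_{k-1})\ \nu_-(dS_a)\,dS_{a+1}\cdots dS_{b-1}\,\nu_+(dS_b),
\]
where $\nu_\pm$ are $\sigma$-finite measures on $\R^d$, and the total mass of $\Lambda$ is positive and finite. We call $|I|$ the length of the system. For a set $B$ of paths, let
\[
H(S)=\beta\sum_{k\in I}\eta_k(S_k),\qquad Z(B)=\int_Be^{H(S)}\Lambda(dS).
\]
The partition function $Z$ is the total mass of $Z(\cdot)$, and the polymer measure is $\mu=Z(\cdot)/Z$. If $I=(0,t]$, $\nu_-=\delta_0$ and $\nu_+$ is the Lebesgue measure, then $Z=|N_t|$. If the two measures are interchanged, then $\ln Z$ is the height at the origin of an interface grown from flat initial data.

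For $U\subset I$, let $\cF_U=\sigma(\eta_k\,;\,k\in U)$. For sequences $\gamma,S$ in $\R^d$ indexed by $\{a,\dots,b\}$, let
\[
\lan\gamma,S\ran=\sum_{k\in I}(\gamma_k-\gamma_{k-1})\cdot(S_k-S_{k-1}),\qquad\|\gamma\|^2=\lan\gamma,\gamma\ran .
\]

\begin{lemma}\label{basic}
\begin{description}
\item[a)] Let $J\subset I$ be an interval. Given $\cF_{I\sm J}$, $Z$ is a.s.\ the partition function of a system on $J$.
\item[b)] Suppose that $\gamma_a=\gamma_b=0$. The sheared environment $\eta^\gamma_k(x)=\eta_k(x+\gamma_k)$ has the same law as $\eta$. Its partition function is
\begin{equation}\label{shear}
Z^\gamma=Z\,\mu[e^{\lan\gamma,S\ran}]\,e^{-\|\gamma\|^2/2},
\end{equation}
and its polymer measure is the law of $S-\gamma$ under
\[
\mu^\gamma(dS)=e^{\lan\gamma,S\ran}\mu(dS)/\mu[e^{\lan\gamma,S\ran}].
\]
The condition $\gamma_b=0$ is not needed if $\nu_+$ is the Lebesgue measure.
\end{description}
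\end{lemma}

\pf For a), integrate out the parts of the path before and after $J$. For b), make the change of variables $S\mapsto S+\gamma$. \qed

We will use three classical facts on Gaussian measures.
\begin{description}
\item[(G1)] {\it Concentration} (e.g., \cite{Le01}): for all $\lambda\in\R$,
\[
\ln P[\exp(\lambda(\ln Z-P[\ln Z]))]\le\lambda^2\beta^2V(0)|I|/2.
\]
\item[(G2)] {\it Pitt's inequality} \cite{Pi82}: if $F\ge0$ is a nondecreasing and $G\ge0$ a nonincreasing function of a Gaussian vector with nonnegative covariances, then $P[FG]\le P[F]P[G]$.
\item[(G3)] {\it Ehrhard's inequality} \cite{Eh83}: if $X$ is a convex function of a Gaussian vector and $\Phi$ is the standard normal distribution function, then $u\mapsto\Phi^{-1}(P(X\le u))$ is concave. Hence $X$ has the law of $h(G)$, where $G$ is standard normal and $h$ is convex and nondecreasing.
\end{description}
These finite-dimensional facts apply to $\ln Z$ and to continuous monotone functions of the variables $Z(B)$. Indeed, replace $\Lambda$ by a multiple of the empirical measure of finitely many independent paths sampled from it. The logarithm of the resulting partition function is a convex Lipschitz function of a Gaussian vector. The law of large numbers then lets us pass to the limit. For (G2) one first truncates $F$ and $G$, and for (G3) one uses the convergence of the quantile functions.

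\subsection{Slow growth and the exponents}

On the lattice, the first order behavior of the population is well understood. The growth is called {\it slow} if $|N_t|/P[|N_t|]\to0$ a.s. For polymers, slow growth is equivalent to localization in terms of the replica overlap \cite{CH02,CSY03}. Yoshida \cite{Yo10} proved this equivalence for general linear stochastic evolutions, including those which may die out. S.~Junk and H.~Lacoin \cite{JL24,JL25} showed that, for the nearest-neighbor polymer, slow growth is always exponentially slow. The localized endpoint distribution was analyzed by E.~Bates and S.~Chatterjee \cite{BC20}.

These results do not say how much $\ln|N_t|$ fluctuates in the slow growth phase, or how far from the origin the favorite sites lie. The expected orders are $t^{\chi}$ and $t^{\xi}$, where $\chi=2\xi-1$ is the growth exponent of the Kardar--Parisi--Zhang (KPZ) class \cite{KPZ86}. For $d=1$ the prediction is $\chi=1/3$, which has been confirmed for solvable polymers \cite{Se12}. For general $d$, the values
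\[
\chi=\frac1{2d+1}\qquad\text{and}\qquad\chi=\frac1{d+2}
\]
were proposed in \cite{WK87} and \cite{KK89} respectively. Neither is now believed to be exact. However, the renormalization scheme of \cite{CGMMP98} gives a decay no faster than $1/d$, and the simulations of \cite{AOF14} support it. A competing prediction is that $\chi=0$ above a finite critical dimension \cite{LK97}.

On the rigorous side, (G1) gives $\chi\le1/2$, and Mejane \cite{Me04} proved $\xi\le3/4$ for every $d$. F.~Comets and Yoshida \cite{CY05} obtained the corresponding bounds in a Poisson environment. For lattice polymers, K.~Alexander and N.~Zygouras \cite{AZ13} proved concentration on the scale $\sqrt{t/\ln t}$, following \cite{BKS03}. A small power was recently gained for rotationally invariant first passage percolation in the plane \cite{BSS26}; see also \cite{AB26}. G.~Ben Arous and P.~Kivimae \cite{BK26} study wandering exponents of an elastic polymer in the mean-field limit of infinite dimension. For a fixed $d\ge2$, the published upper bounds known to us for polymers in the slow growth phase all have the exponent $\chi=1/2$.

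\subsection{The results}\label{results}

Our main result is the following.

\begin{theorem}\label{T2}
There is a universal constant $C_0$ such that the following holds with $\chi_d$ as in (\ref{chi}). For every $d,\beta,V$ there is $A<\infty$ such that every system of length $t$ satisfies
\begin{equation}\label{main}
P\Big[\exp\Big(\frac{|\ln Z-P[\ln Z]|}{A\,t^{\chi_d}}\Big)\Big]\le2 .
\end{equation}
\end{theorem}

Let us explain where $1/d$ comes from. We bias the environment by $Z^\theta$, with $\theta$ small. If $\ln Z$ fluctuates by much more than $1/\theta$, then the biased environment contains a favorable path, and it carries information which distinguishes it from $P$. Any part of the time interval which carries such information pins the polymer. If an early part and a late part are {\it separately} informative, then each of them locates the favorable path. For the two locations in $\R^d$ to match, the total information must be at least of order $d$ (Proposition \ref{key}).

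Below this level, therefore, the information does not add up over time. Almost all of it is destroyed by resampling a suitable subinterval, shorter by a fixed factor. Only a bounded amount is lost in this reduction, so it can be repeated $cd$ times (Proposition \ref{trace}). The outcome is that the fluctuations grow by at most a universal factor when the time is multiplied by $e^{cd}$.

This picture is suggested by polymers on hierarchical lattices with many branches \cite{DG89}. Several of our tools have a history as well. The biased measure is a fractional version of the size-biased measure of \cite{Bi04,JL24}. Shear invariance is a basic tool for this model \cite{BL19}. Lemma \ref{touch} is a positive temperature relative of the van den Berg--Kesten inequality \cite{BK85}. Our use of (G3) for lower tails follows \cite{PV18}. A multi-scale passage from sensitivity under resampling to variance bounds, by different means, appears in \cite{BSS26}. The new steps are Propositions \ref{trace} and \ref{key} and the induction of section \ref{induction}.

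\medskip
\noindent{\bf Remarks} {\bf 1)} We prove only upper bounds. The constant $C_0$ given by the proof is very large, so the theorems improve on (G1) only in high dimension.\\
{\bf 2)} The exact identity (\ref{shear}) is essential in section \ref{sec:key}. For this reason the proof does not cover the lattice models of \cite{Yo10}.

\medskip
The passage from concentration to b) and c) of Theorem \ref{T1} follows known lines, cf.\ \cite{AZ13,Me04}.

\medskip
\noindent{\bf Proof of Theorem \ref{T1}:}
Part a) is immediate from (\ref{main}). Let $Z=|N_t|$, $m(t)=P[\ln Z]$ and $\theta=1/(At^{\chi_d})$, where $A\ge1$ is the constant in (\ref{main}). By (\ref{main}) and Lemma \ref{basic}b), for $\gamma_0=0$,
\claim{1}{P[Z^{\pm\theta}]\le2e^{\pm\theta m(t)},\qquad P\big[Z^\theta\mu[e^{\lan\gamma,S\ran}]^\theta\big]=e^{\theta\|\gamma\|^2/2}P[Z^\theta].}
For a unit vector $\omega$ and $u\ge0$, the choice $\gamma_k=ku\omega/t$ gives
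\[
P[Z^\theta\rho_t(\omega\cdot x\ge u)^\theta]\le e^{-\theta u^2/(2t)}P[Z^\theta].
\]
By the Schwarz inequality, it follows that
\claim{2}{P[\rho_t(\omega\cdot x\ge u)^{\theta/2}]\le2e^{-\theta u^2/(4t)}.}
Applying 2) in the $2d$ coordinate directions, we get c).

Let $Z'(x)$ be the total population at time $2t$ which descends from a unit mass placed at $x$ at time $t$. Then $|N_{2t}|=Z\int Z'(x)\rho_t(dx)$. The same decomposition for unequal times, with Jensen's inequality, shows that $m$ is superadditive. Since $m(t)\le\beta^2V(0)t/2$, the limit $\psi=\lim m(t)/t=\sup m(t)/t$ is finite.

Let $\Delta_z=z+[-\frac12,\frac12)^d$ for $z\in\Z^d$. By 2), $\sum_zP[\rho_t(\Delta_z)^\theta]\le At^d$. For $x\in\Delta_0$, we have $g(y-x)\le g(y)\sum_ve^{v\cdot y}$, where $v$ runs over the corners of $\Delta_0$. Hence 1), with $\gamma_k=v$ for $k\ge1$, gives $P[\sup_{\Delta_z}(Z')^\theta]\le Ae^{\theta m(t)}$. Therefore
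\[
m(2t)-m(t)\le\frac1\theta\ln\sum_zP[\rho_t(\Delta_z)^\theta]\,P\Big[\sup_{\Delta_z}(Z')^\theta\Big]\le m(t)+At^{\chi_d}\ln(1+t).
\]
We divide by $2t$ and sum along $t,2t,4t,\dots$ to get the first part of b). The second part follows from the first, (\ref{main}) and the Borel--Cantelli lemma. \qed

\section{Proof of Theorem \ref{T2}}

By (G1), the bound (\ref{main}) holds with the exponent $1/2$. We may therefore assume in this section that $d$ exceeds any given universal constant.

\subsection{A reformulation in terms of information}

Let $0<\theta\le1/4$. Let $\phi:(0,\infty)\to(0,\infty)$ satisfy
\begin{equation}\label{phi}
r^\theta\le\phi(rz)/\phi(z)\le r^{2\theta}\qquad\text{for all }r\ge1,\ z>0,
\end{equation}
and set $\phi(0)=0$. Given a system on $I$, we define
\[
f=\frac{\phi(Z)}{P[\phi(Z)]},\qquad Q(d\eta\,dS)=f\,P(d\eta)\,\mu(dS),\qquad f_U=P[f|\cF_U]\quad(U\subset I).
\]
We call such a measure $Q$ a {\it $\theta$-tilt}. We think of $\ln f_U$ as the information carried by the times in $U$. The next lemma says that revealing a set of times gains essentially no more information than is lost by erasing it.

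\begin{lemma}\label{compare}
Let $W\subset W'\subset I$ and $U\subset I\sm W'$. Then, for all $u\ge0$,
\[
Q\big(f_{U\cup W}/f_U\ge e^uf/f_{I\sm W'}\big)\le e^{-u}.
\]
\end{lemma}

\pf The variable $G=f_{U\cup W}/f_U$ satisfies $P[G|\cF_{I\sm W'}]=1$. Thus $Q[Gf_{I\sm W'}/f]=1$, and Markov's inequality applies. \qed

For $\phi(z)=z^\theta$ we write $Q=Q_\theta$, and we put
\[
i(J)=\ln\big(Z^\theta/P[Z^\theta|\cF_{I\sm J}]\big),\qquad J\subset I.
\]
Let $D_n(\theta)$ be the supremum of $\ln P[Z^\theta]-\theta P[\ln Z]$ over all systems of length at most $n$. By H\"older's inequality, $D_n(\theta)/\theta$ is nondecreasing in $\theta$. By Lemma \ref{basic}a) and Jensen's inequality,
\begin{equation}\label{iD}
Q_\theta[e^{i(J)}]\le\exp(D_{|J|}(2\theta)).
\end{equation}
In the other direction, we have the following.

\begin{lemma}\label{ehr}
There is $C_1\ge1$ with the following property. If $K\ge1$ and $Q_\theta(i(I)\le K)\ge1/2$, then
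\[
P\big[\exp(|i(I)|/(C_1K))\big]\le2,\quad\text{and hence}\quad\ln P[Z^\theta]-\theta P[\ln Z]\le C_1K.
\]
\end{lemma}

\pf Let $X=i(I)$, so that $P[e^X]=1$. Since $Q_\theta(X<-2)\le e^{-2}$, the assumption gives $P(X\ge-2)\ge e^{-K}/3$. Take $h$ and $G$ as in (G3), and let $z_0=3\sqrt K$. Then $P(G\ge z_0)<e^{-K}/3$, so that $h(z_0)\ge-2$. By Markov's inequality, $h(2z_0)\le-\ln P(G\ge2z_0)\le CK$. By convexity, for $z\le z_0$,
\[
h(z)\ge h(z_0)-\frac{z_0-z}{z_0}\big(h(2z_0)-h(z_0)\big)\ge-CK(1+|z|).
\]
The last bound also holds for $z\ge z_0$, by monotonicity. Together with $P[e^X]=1$, this proves the first assertion. The second follows from Jensen's inequality, since its left-hand side is $-P[X]$. \qed

We say that the pair $(n,\theta)$ is {\it admissible} if
\begin{equation}\label{adm}
0<\theta\le\tfrac14,\qquad r_V^2\theta+r_V\theta^{1/4}\le1,\qquad2n5^d\exp(-\theta^{-1/2}/16)\le e^{-d}.
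\end{equation}
Admissibility is preserved when $n$ or $\theta$ decreases, and it implies $n^\theta\le e$.

For a constant $\delta>0$, to be fixed in the next proposition, we consider the following property of short intervals which lie far from the boundary.
\begin{description}
\item[${\sf H}(m,n,\theta)$:] For every system, on any interval $I$, and every interval $J\subset I$ with $|J|\le m$ and ${\rm dist}(J,\partial I)\ge n$,
\[
Q_\theta(i(J)\ge u)\le e^{\delta d-u/2}\qquad\text{for all }u\ge0.
\]
\end{description}
A weaker form of this property extends, with no change of $\theta$, to intervals which are longer by a factor exponential in $d$.

\begin{proposition}\label{trace}
There are universal constants $\delta\in(0,10^{-2})$, $d_0$ and an integer $m_0\ge1000$ such that the following holds for $d\ge d_0$, with $R=\lfloor e^{\delta d/10}\rfloor$. Suppose that $m\ge m_0$, that $(R^2m,\theta)$ is admissible, and that ${\sf H}(m,n,\theta)$ holds. Then, for every system with $|I|\le R^2m$ and every interval $J\subset I$ with ${\rm dist}(J,\partial I)\ge8|J|+n$,
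\[
Q_\theta(i(J)\ge d)\le e^{-\delta d}.
\]
\end{proposition}

The proof is given in section \ref{sec:trace}. We first use the proposition to prove the theorem.

\subsection{The induction on scales}\label{induction}

Let $L\ge28C_1$ be a universal constant, to be chosen large. Put
\[
n_j=m_0R^j,\qquad\theta_j=\theta_0L^{-j},\qquad j\ge0.
\]
Here $\ln n_j$ grows linearly in $j$, whereas $\theta_j^{-1/2}$ grows exponentially. So if $\theta_0=\theta_0(d,\beta,V)$ is small enough, all the pairs $(n_{j+2},\theta_j)$ are admissible. We show that, for all $j\ge0$:
\begin{description}
\item[(A$_j$)] ${\sf H}(n_j,n_{j+1},\theta)$ holds for all $\theta\le\theta_j$.
\item[(B$_j$)] $Q_{\theta_j}(i(I)\le14d^2)\ge1/2$ for all systems with $|I|\le n_{j+2}$.
\end{description}
By (G1), we can take $\theta_0$ so small that $D_{n_2}(2\theta_0)\le\ln2$. Then (A$_0$) and (B$_0$) follow from (\ref{iD}). Suppose now that (A$_j$) and (B$_j$) hold. By Lemma \ref{ehr},
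\begin{equation}\label{Dbound}
D_{n_{j+2}}(\lambda)\le14C_1d^2\lambda/\theta_j\qquad\text{for all }\lambda\le\theta_j.
\end{equation}

\noindent{\it Proof of} (A$_{j+1}$): Let $\lambda=\theta_j/\sqrt L$ and $\theta\le\theta_{j+1}$, so that $\theta/\lambda\le1/\sqrt L\le1/2$. Fix a system on $I$. For an interval $J\subset I$, let
\[
Y_J=P[Z^\lambda|\cF_{I\sm J}]^{1/\lambda},\qquad\Gamma(J)=\ln\frac{P[Y_J^\theta]}{P[Z^\theta]},\qquad Q^J=\frac{Z^\lambda Y_J^{\theta-\lambda}}{P[Y_J^\theta]}\,P.
\]
By Jensen's inequality, $\Gamma$ is nonnegative and increases with $J$. On $\cF_{I\sm J}$, the probability measure $Q^J$ has density $Y_J^\theta/P[Y_J^\theta]$. Given $\cF_{I\sm J}$, it is the law of the environment under $Q_\lambda$ for a system on $J$.

Now let $|J|\le n_{j+1}$ and ${\rm dist}(J,\partial I)\ge n_{j+2}$. Choose concentric intervals $J_0\subset\dots\subset J_N$ such that
\[
J\subset J_0,\qquad|J_l|=19^ln_{j+1},\qquad N=\lfloor\ln R/\ln19\rfloor\ge\delta d/40.
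\]
Then $|J_N|\le n_{j+2}$, and hence $J_N\subset I$. Applying (\ref{Dbound}) conditionally on $\cF_{I\sm J_N}$, and then Jensen's inequality, we get $\Gamma(J_N)\le14C_1d^2\theta/\theta_j$. Thus there is $l<N$ such that
\claim{1}{\Delta\stackrel{\rm def}{=}\Gamma(J_{l+1})-\Gamma(J_l)\le\frac{560\,C_1d\,\theta}{\delta\,\theta_j}.}
Since $Q^{J_l}[(Y_{J_{l+1}}/Y_{J_l})^\theta]=e^\Delta$, the relative entropy of $Q^{J_l}$ with respect to $Q^{J_{l+1}}$ is
\claim{2}{\Delta+(\lambda-\theta)\,Q^{J_l}\Big[\ln\frac{Y_{J_{l+1}}}{Y_{J_l}}\Big]\le\frac\lambda\theta\,\Delta\le\frac{560\,C_1d}{\delta\sqrt L}\le\frac{\delta d}4,}
provided that $L$ is large.

Let $E=\{Z^\lambda\ge e^dY_{J_l}^\lambda\}$. We have ${\rm dist}(J_l,\partial J_{l+1})=9|J_l|\ge8|J_l|+n_{j+1}$. Hence (A$_j$) and Proposition \ref{trace}, applied to the conditioned system on $J_{l+1}$, give $Q^{J_{l+1}}(E)\le e^{-\delta d}$. By 2) and the entropy inequality,
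\[
Q^{J_l}(E)\le\frac{\delta d/4+\ln2}{\delta d}\le\frac13 .
\]
Consequently, the event $\{Q^{J_l}(E|\cF_{I\sm J_l})\le1/2\}$ has $Q^{J_l}$-probability at least $1/3$. On this event, Lemma \ref{ehr} and Jensen's inequality show that
\[
Y_{J_l}^\theta\le e^{C_1d\theta/\lambda}P[Z^\theta|\cF_{I\sm J_l}].
\]
We integrate over the event with respect to $P$, and obtain $P[Y_{J_l}^\theta]/3\le e^{C_1d/\sqrt L}P[Z^\theta]$. For large $L$ and $d$, this implies
\claim{3}{\Gamma(J)\le\Gamma(J_l)\le\delta d-\ln2.}
Finally, $P[Z^{2\theta}|\cF_{I\sm J}]\le Y_J^{2\theta}$, because $2\theta\le\lambda$. Hence both $Z^\theta/Y_J^\theta$ and $Y_J^\theta/P[Z^\theta|\cF_{I\sm J}]$ have $Q_\theta$-expectation at most $e^{\Gamma(J)}$. Their product is $e^{i(J)}$, so $Q_\theta(i(J)\ge u)\le2e^{\Gamma(J)-u/2}$. With 3), this proves (A$_{j+1}$).

\medskip
\noindent{\it Proof of} (B$_{j+1}$): Let $\theta=\theta_{j+1}$, $n=n_{j+2}$ and $|I|\le Rn$. We partition $I$ into at most four intervals of length at most $n$, and at most $d$ intervals $J$ with ${\rm dist}(J,\partial I)\ge8|J|+n$. This is trivial if $|I|\le4n$. Otherwise, we take two intervals of length $n$ at each end and then proceed towards the midpoint, using the length $\lfloor r/16\rfloor$ at distance $r$ from the boundary. The number of steps is at most $40(1+\ln R)\le d$.

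For the intervals of the first kind, (\ref{Dbound}) gives $D_n(2\theta)\le d^2$, so that $Q_\theta(i(J)\ge d^2+d)\le e^{-d}$ by (\ref{iD}). For those of the second kind, $Q_\theta(i(J)\ge d)\le e^{-\delta d}$ by (A$_{j+1}$) and Proposition \ref{trace}.

With $I=(a,b]$, $i(I)$ is the sum of $\ln(f_{(a,t]}/f_{(a,s]})$ over the intervals $J=(s,t]$ of the partition. By Lemma \ref{compare}, each term is at most $i(J)+d$, except with probability $e^{-d}$. Hence
\[
i(I)\le4(d^2+2d)+2d^2\le14d^2,
\]
except with probability $de^{-\delta d}+(d+8)e^{-d}\le1/2$. This completes the induction.

\medskip
\noindent{\bf Proof of Theorem \ref{T2}:} Given a system of length $t$, let $j\ge0$ be the smallest integer with $t\le n_{j+2}$. Then $R^j\le t$, and so
\[
1/\theta_j\le\theta_0^{-1}\,t^{\ln L/\ln R},\qquad\frac{\ln L}{\ln R}\le\frac{20\ln L}{\delta d}.
\]
For $\theta=\theta_j$, we have $\theta(\ln Z-P[\ln Z])=i(I)-P[i(I)]$. Therefore (\ref{main}) follows from (B$_j$) and Lemma \ref{ehr}. \qed

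\subsection{Proof of Proposition \ref{trace}}\label{sec:trace}

The dimension enters through the following estimate, which is proved in section \ref{sec:key}. We fix $\alpha=10^{-9}$.

\begin{proposition}\label{key}
There are universal constants $M,C,c$ such that the following holds. Consider a system on $(a,b]$ of length $n\ge M$, and a $\theta$-tilt $Q$, where $(n,\theta)$ is admissible. Let $a<s<s'<t'<t<b$ be integers with
\[
\min(s-a,\ t'-s',\ b-t)\ge n/20.
\]
Then, for $0\le K\le\alpha d$,
\begin{equation}\label{keyeq}
Q\Big(f_{(a,s']}\ge e^Kf_{(a,s]},\ \ f_{(t',b]}\ge e^Kf_{(t,b]},\ \ f\le e^{\alpha d}\Big)\le Ce^{-cK}.
\end{equation}
\end{proposition}

We take $m_0\ge\max(M,1000)$, and consider a system on $I$ as in Proposition \ref{trace}.

\medskip
\noindent{\it Step 1: A noisy observation of $\ln Z$.} We replace $i(J)$ by a quantity which, after conditioning on one auxiliary variable, does not depend on the environment in $J$. Extend $Q_\theta$ by an independent variable $\zeta$ with density $e^{-|u|/3}/6$, and put $X=\theta\ln Z+\zeta$. The joint law of $(\eta,X)$ is
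\[
\frac{\phi_x(Z)}{6P[Z^\theta]}\,P(d\eta)\,dx,\qquad\text{where }\phi_x(z)=z^\theta\exp(-|\theta\ln z-x|/3).
\]
The function $\phi_x$ satisfies (\ref{phi}) with $2\theta/3$ in place of $\theta$. So, given $X$ and $\cF_{I\sm J}$, the environment in $J$ follows a $(2\theta/3)$-tilt of a system on $J$. Let
\[
\ell(J)=X-\ln P[\phi_x(Z)|\cF_{I\sm J}]\big|_{x=X}.
\]
We see from the definitions that, for $J\subset J'\subset I$,
\claim{1}{\ell(J)\ge i(J)+\zeta,\qquad Q_\theta\big[e^{\ell(J)-\ell(J')}\,\big|\,X,\cF_{I\sm J'}\big]=1.}
Let $\e\le1/24$ be a universal constant, to be fixed in Step 3. We set
\[
K_0=\frac{\alpha d}6,\qquad\delta=\frac{\e\alpha}{48},\qquad F(u)=\exp\big(\e\min(\max(u,0),K_0)\big),\qquad\pi(J)=Q_\theta[F(\ell(J))].
\]
Then $1\le F\le e^{\e K_0}=e^{8\delta d}$, and $F(u+v)\le e^{\e\max(v,0)}F(u)$. We claim that
\claim{2}{\pi(J)\le4e^{\delta d}\qquad\text{if }|J|\le m\text{ and }{\rm dist}(J,\partial I)\ge n.}
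Indeed, given $\cF_{I\sm J}$, the variable $i(J)+\zeta$ is a translate of $X$. Its conditional density at $v$ is $e^{v-\ell(J)}/6$, where $\ell(J)$ is evaluated at the corresponding value of $X$. Thus
\[
Q_\theta\big(\ell(J)\ge u,\ i(J)+\zeta\le u/2\big)\le e^{-u/2}.
\]
By ${\sf H}(m,n,\theta)$, we get, for $u\ge0$,
\[
Q_\theta(\ell(J)\ge u)\le e^{-u/2}+e^{\delta d-u/8}+e^{-u/12}\le3e^{\delta d-u/12}.
\]
Since $\e\le1/24$, integration gives 2).

\medskip
\noindent{\it Step 2: A recursive inequality.} Let $J=(s,t]$ have length $\tau>m$. Put
\[
a=s-\lceil\tau/10\rceil,\qquad b=t+\lceil\tau/10\rceil,\qquad s'=s+\lfloor0.45\tau\rfloor,\qquad t'=t-\lfloor0.45\tau\rfloor,
\]
\[
J^+=(a,b],\qquad J_1=(s',b],\qquad J_2=(a,t'],
\]
and suppose that $J^+\subset I$. We show that there are $C_2\ge1$ and $c_2>0$, independent of $\e$, such that for $0\le K\le\alpha d$,
\claim{3}{\pi(J)\le2e^{2\e K}\big(\pi(J_1)+\pi(J_2)\big)+C_2e^{-c_2K}\pi(J^+).}
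In this step, $f$ denotes the density of the tilt on $J^+$ obtained by conditioning on $X$ and $\cF_{I\sm J^+}$. Then
\[
\ln\frac{f_{(a,s']}}{f_{(a,s]}}=\ell((s,b])-\ell(J_1),\qquad\ln\frac{f_{(t',b]}}{f_{(t,b]}}=\ell((a,t])-\ell(J_2),
\]
\[
\ell(J_l)=\ln\frac f{f_{J^+\sm J_l}}+\zeta+\frac{|\zeta|}3,\qquad l=1,2.
\]
We split the expectation $\pi(J)$ according to the events
\[
E_1=\Big\{\max_{l=1,2}\ell(J_l)\ge\min(\ell(J)-2K,\ K_0)\Big\},
\]
\[
E_2=E_1^c\cap\{f>e^{\alpha d}\},\qquad E_3=E_1^c\cap\{f\le e^{\alpha d}\}.
\]
The contribution of $E_1$ is at most $e^{2\e K}(\pi(J_1)+\pi(J_2))$.

By Lemma \ref{compare}, $f_{(a,s']}\le e^{2K_0}f/f_{J^+\sm J_2}$, except with probability $e^{-2K_0}$. When this inequality holds and $f>e^{\alpha d}=e^{6K_0}$, one of the two ratios $f/f_{J^+\sm J_l}$ exceeds $e^{2K_0}$. If in addition $|\zeta|\le K_0$, then $E_1$ occurs. Hence $Q_\theta(E_2)\le e^{-2K_0}+e^{-K_0/3}$. Since $F\le e^{\e K_0}$, the contribution of $E_2$ is at most $2\le\pi(J_1)+\pi(J_2)$.

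On $E_3$, either $\ell(J)$ exceeds one of $\ell((s,b])$ and $\ell((a,t])$ by more than $K$, or the event in (\ref{keyeq}) occurs. By 1) and Proposition \ref{key},
\[
Q_\theta(E_3|X,\cF_{I\sm J^+})\le2e^{-K}+Ce^{-cK}.
\]
By 1) again,
\[
Q_\theta[F(\ell(J))^2|X,\cF_{I\sm J^+}]\le2F(\ell(J^+))^2 .
\]
The conditional Schwarz inequality bounds the contribution of $E_3$ by $C_2e^{-c_2K}\pi(J^+)$. This proves 3).

\medskip
\noindent{\it Step 3: A maximum principle.} We fix $\e\le1/24$ so that
\[
2\e/c_2\le0.4,\qquad2\e\ln(50C_2)/c_2\le1.
\]
Let $J_*\subset I$ satisfy ${\rm dist}(J_*,\partial I)\ge8|J_*|+n$. Write $o(J)$ for the midpoint of $J$, and define
\[
r(J)=\frac{|o(J)-o(J_*)|+2|J|}{8|J_*|},\qquad\Psi(J)=\max(1,\,2|J|/m)^{10}\exp(\e K_0r(J)).
\]
We claim that
\claim{4}{\pi(J)\le4e^{\delta d}\Psi(J)\qquad\text{for all intervals }J\subset I.}
It suffices to check this for an interval $J$ which maximizes $\pi/\Psi$. If $r(J)\ge1$, then $\pi(J)\le e^{\e K_0}\le\Psi(J)$. If $r(J)<1$, then $J^+\subset I$ and ${\rm dist}(J,\partial I)\ge n$, so that 2) applies when $|J|\le m$.

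It remains to exclude the case where $r(J)<1$ and $\tau=|J|>m$. In this case $o(J^+)=o(J)$, $|J^+|\le1.25\tau$, and
\[
0.6\tau\le|J_l|\le0.66\tau,\qquad|o(J_l)-o(J)|\le0.28\tau,\qquad l=1,2.
\]
Put $u=\e K_0\tau/(8|J_*|)$, so that $u\le\e K_0/2$. Then
\[
\Psi(J_l)\le0.66^{10}e^{-0.4u}\Psi(J),\qquad\Psi(J^+)\le1.25^{10}e^{u/2}\Psi(J).
\]
We apply 3) with $K=(u+\ln(50C_2))/c_2$, which is at most $\alpha d$ for large $d$. By the maximality of $J$,
\[
1\le4e^{2\e K}\,0.66^{10}e^{-0.4u}+C_2e^{-c_2K}\,1.25^{10}e^{u/2}\le4e\cdot0.66^{10}+\frac{1.25^{10}}{50}<1.
\]
This contradiction proves 4).

Since $r(J_*)=1/4$ and $|J_*|\le R^2m$, it follows from 4) that
\[
Q_\theta(\ell(J_*)\ge K_0)\le e^{-8\delta d}\cdot4e^{\delta d}(2R^2)^{10}e^{2\delta d}\le2^{12}e^{-3\delta d}.
\]
By 1) and $2K_0\le d$, we conclude that, for large $d$,
\[
Q_\theta(i(J_*)\ge d)\le2^{12}e^{-3\delta d}+e^{-K_0/3}\le e^{-\delta d}.
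\]
\qed

\section{Proof of Proposition \ref{key}}\label{sec:key}

In this section we fix a system on $I=(a,b]$ of length $n$, and a $\theta$-tilt $Q$, where $(n,\theta)$ is admissible. We normalize $\phi$ so that $f=\phi(Z)$. The natural spatial scale under $Q$ is
\[
w=\sqrt{n/\theta}.
\]

\subsection{Regular paths}

We measure a set $B$ of paths by $Q[\mu(B)^\theta]$. This quantity is subadditive in $B$, and it dominates $Q(S\in B)$.

The boundary data being arbitrary, we have no control on the overall slope of a path. We remove the slope by setting
\[
S^\circ_k=S_k-S_a-\frac{k-a}n(S_b-S_a).
\]
Let $1\le h\le d$, and let $\Pi$ be an orthogonal projection of $\R^d$ of rank at most $h$. We call $S$ {\it $(\Pi,h)$-regular} if
\begin{align}
|\Pi(S^\circ_l-S^\circ_k)|&\le110\sqrt h\,w\,((l-k)/n)^{1/4}&&\text{for }a\le k<l\le b,\label{reg1}\\
|S_{k+1}-2S_k+S_{k-1}|&\le\theta^{-3/4}&&\text{for }a<k<b.\label{reg2}
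\end{align}

\begin{lemma}\label{cap}
\begin{description}
\item[a)] If $\gamma\ne0$ vanishes at $a$, at $b$ and on $U\subset I$, then, for $u\ge0$,
\begin{align*}
Q\big[\mu[e^{\lan\gamma,S\ran}]^\theta\,\big|\,\cF_U\big]&\le2\exp(\theta\|\gamma\|^2/2),\\
Q\big[\mu(\lan\gamma,S\ran\ge u)^\theta\,\big|\,\cF_U\big]&\le2\exp\big(-\theta u^2/(2\|\gamma\|^2)\big).
\end{align*}
\item[b)] $Q\big[\mu(S\text{ is not $(\Pi,h)$-regular})^\theta\big]\le2e^{-h}$.
\end{description}
\end{lemma}

\pf a) By (\ref{phi}), $(Z^\gamma/Z)^\theta\le1+\phi(Z^\gamma)/\phi(Z)$. The shear preserves $P$ and fixes the fields at the times in $U$. So the right-hand side has conditional $Q$-expectation $2$, and the first bound follows from (\ref{shear}). For the second, apply the first to $u\gamma/\|\gamma\|^2$ and use Markov's inequality under $\mu$.

b) Let $(v_k)_{k\in I}$ be real numbers with sum zero and Euclidean norm $|v|>0$, and let $T(S)=\sum_kv_k(S_k-S_{k-1})$. For a unit vector $\omega$, we have $\omega\cdot T(S)=\lan\gamma,S\ran$, with $\gamma_a=\gamma_b=0$ and $\|\gamma\|=|v|$. The unit sphere of the range of $\Pi$ has a $\frac12$-net with at most $5^h$ points. Thus a) gives
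\claim{1}{Q\big[\mu\big(|\Pi T(S)|\ge2u|v|/\sqrt\theta\big)^\theta\big]\le2\cdot5^he^{-u^2/2}.}
Second differences are of this form, with $|v|^2=2$. By 1) for the identity projection and by (\ref{adm}), the failure of (\ref{reg2}) contributes at most $e^{-d}$.

The increment $S^\circ_l-S^\circ_k$ is also of this form, with $|v|^2\le l-k$. Let $2^j\le n$ and $z_j=n2^{-j}$. There are at most $z_j$ dyadic intervals $(a+l2^j,a+(l+1)2^j]$ in $I$. We apply 1) to each of them, with $u=4\sqrt h\,z_j^{1/4}$. Since
\[
\sum_j2z_j5^h\exp(-8h\sqrt{z_j})\le e^{-h},
\]
we may restrict attention to paths for which every such increment of $\Pi S^\circ$ has norm at most $8\sqrt h\,w\,z_j^{-1/4}$. Any interval is a disjoint union of dyadic intervals, with at most two of each length. Since $16/(1-2^{-1/4})\le110$, these paths satisfy (\ref{reg1}). \qed

\subsection{Localization of two replicas}

For $U\subset I$, let $Q_U$ be the law of two copies $(\eta,S)$ and $(\eta',S')$ of $Q$ which share the fields at the times in $U$, and which are conditionally independent given these fields. Primes indicate quantities computed from $\eta'$. Let $P_U$ be the analogous coupling of two copies of $P$. Under $Q_U$, the pair $(\eta,\eta')$ has density $ff'/f_U$ with respect to $P_U$. Given the two environments, $(S,S')$ has law $\mu\otimes\mu'$.

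For $W\subset I$, we consider the set of paths which avoid $S$ during $W$:
\[
O_W(S)=\{S'\,;\,|S'_k-S_k|>r_V\text{ for all }k\in W\}.
\]
The first lemma says that replicas meet wherever information is gained.

\begin{lemma}\label{touch}
If $W\subset U$, then $Q_U\big[\mu'(O_W(S))^{2\theta}\,f_U/f_{U\sm W}\big]\le1$.
\end{lemma}

\pf Let $F_S=\phi(Z'(O_W(S)))$. By (\ref{phi}), $f'\mu'(O_W(S))^{2\theta}\le F_S\le f'$. So the expectation in question is at most
\claim{1}{P_U\Big[\frac1{f_{U\sm W}}\int e^{H(S)}\,\frac{\phi(Z)}Z\,F_S\ \Lambda(dS)\Big].}
We fix $S$ and all the fields at times outside $W$, and denote by $P^W$ the integration over the shared fields $(\eta_k)_{k\in W}$. As functions of these fields, $F_S$ is nondecreasing, and $\phi(Z)/Z$ is nonincreasing because $2\theta\le1$. Biasing $P^W$ by $e^{H(S)}$ adds the mean $\beta V(\cdot-S_k)$ to $\eta_k$, and leaves the covariances unchanged. By (\ref{V}), this shift does not affect $F_S$. Hence (G2), applied to the biased measure, gives
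\[
P^W\Big[e^{H(S)}\frac{\phi(Z)}ZF_S\Big]\le P^W\Big[e^{H(S)}\frac{\phi(Z)}Z\Big]P^W[F_S]\le P^W\Big[e^{H(S)}\frac{\phi(Z)}Z\Big]P^W[f'].
\]
The $\Lambda$-integral of the right-hand side is $P^W[f]P^W[f']$. Integrating over the unshared fields turns this into $f_{U\sm W}^2$. Thus 1) is at most $P[f_{U\sm W}]=1$. \qed

Next, we show that replicas which meet can exchange their halves. We call $S,S'$ {\it exchangeable at} $j$ if $D=S-S'$ satisfies $D_j\cdot D_{j+1}\le1/\theta$. Suppose that both paths satisfy (\ref{reg2}), and that $|D_k|\le r_V$ for some $a<k<b$. Then
\[
D_k\cdot(D_{k-1}+D_{k+1})\le2r_V^2+2r_V\theta^{-3/4}\le2/\theta,
\]
and therefore
\begin{equation}\label{exch}
S,S'\text{ are exchangeable at $k-1$ or at $k$.}
\end{equation}
Let $S*_jS'$ be the path which equals $S$ up to time $j$, and $S'$ from time $j+1$ on.

\begin{lemma}\label{swap}
Let $B$ be a set of paths and $\mathcal J\subset\{a,\dots,b-1\}$. Suppose one of the following.
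\begin{description}
\item[a)] For all $j\in\mathcal J$, $\eta=\eta'$ on $(a,j]$, and $Y^j=S*_jS'$.
\item[b)] For all $j\in\mathcal J$, $\eta=\eta'$ on $(j,b]$, and $Y^j=S'*_jS$.
\end{description}
Let $E$ be the event that, for some $j\in\mathcal J$, $S,S'$ are exchangeable at $j$ and $Y^j\in B$. Then
\[
\mu\otimes\mu'(E)\le\big(\mu\otimes\mu'(E)\big)^\theta\le e^2\mu'(B)^\theta.
\]
\end{lemma}

\pf Fix $j$, and interchange the parts of $S$ and $S'$ on the side where the environments are assumed to agree. This map is an involution, and it replaces $S'$ by $Y^j$. It preserves $H(S)+H'(S')$ and the underlying product measure on the coordinates. It multiplies the product of the Gaussian kernels by $\exp(-D_j\cdot D_{j+1})$. Hence the index $j$ contributes at most $e^{1/\theta}\mu'(B)$ to $\mu\otimes\mu'(E)$. We sum over $j$ and use $n^\theta\le e$. \qed

Combining the two lemmas, we find that a short informative window determines the position of the polymer.

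\begin{lemma}\label{pin}
There is a universal integer $M\ge40$ such that the following holds if $n\ge M$. Let $W=(p,q]$ satisfy $p>a$, $|W|\le n/M$ and $b-q\ge n/20$. Let $(p,b]\subset U\subset I$, let $(\Pi,h)$ be as above, and put
\[
B_{\Pi,h}(S)=\{S'\,;\,|\Pi(S'_p-S_p)|>10^{-4}\sqrt h\,w\}.
\]
Then, for $0\le\kappa\le h$,
\[
Q_U\big[\mu'(B_{\Pi,h}(S))^{2\theta}:f_U\ge e^\kappa f_{U\sm W}\big]\le Ce^{-\kappa}.
\]
\end{lemma}

\pf Regular means $(\Pi,h)$-regular in this proof. Suppose that $S$ and $Y=S'*_jS$ are regular, where $p\le j\le q$. The path $D=\Pi(Y-S)$ vanishes from time $j+1$ on, and $D_p=\Pi(S'_p-S_p)$. It is the sum of $D^\circ$ and an affine path. Since $b-j-1\ge n/40$, (\ref{reg1}) shows that the slope of this affine path is at most $C\sqrt h\,w/n$ in norm. Since $j+1-p\le2n/M$, another application of (\ref{reg1}) gives
\[
|D_p|=|D_{j+1}-D_p|\le C\sqrt h\,w\,M^{-1/4}.
\]
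We choose $M$ so that the right-hand side is at most $10^{-4}\sqrt h\,w$.

In view of (\ref{exch}), it follows that, for regular $S$, the set $B_{\Pi,h}(S)$ is covered by the following three sets:
\begin{description}
\item[i)] $O_W(S)$;
\item[ii)] the set of irregular paths $S'$;
\item[iii)] the set of $S'$ such that, for some $p\le j\le q$, $S,S'$ are exchangeable at $j$ and $S'*_jS$ is irregular.
\end{description}
By Lemma \ref{touch}, i) contributes at most $e^{-\kappa}$ to the expectation. By Lemma \ref{cap}b), ii) contributes at most $2e^{-h}$, and so does the event that $S$ is irregular. For iii), we lower the exponent from $2\theta$ to $\theta$, and use Jensen's inequality in $S$. Lemmas \ref{swap}b) and \ref{cap}b) then bound its contribution by $2e^{2-h}$. \qed

\subsection{Two informative parts}

We now prove Proposition \ref{key}, with $M$ from Lemma \ref{pin}. Put $k=K/(8M)$ and $U=(a,s']$. We may assume that $k\ge2$. Note that $2k\le\alpha d$.

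Divide $(t',t]$ into at most $2M$ windows of length at most $n/M$. On the event in (\ref{keyeq}), one of the windows $W=(p,q]$ satisfies $f_{(p,b]}\ge e^{4k}f_{(q,b]}$. For a given window, Lemma \ref{compare} shows that this implies $f\ge e^{2k}f_{I\sm W}$, except with probability $e^{-2k}$. Also, $Q(f_U\le e^{-\alpha d})\le e^{-\alpha d}$. It is therefore enough to prove, for each fixed window, that
\begin{equation}\label{goal}
Q(G)\le Ce^{-ck},
\end{equation}
where
\[
G=\big\{f_U\ge e^{2k}f_{(a,s]},\ \ f_{(p,b]}\ge e^{2k}f_{(q,b]},\ \ f\ge e^{2k}f_{I\sm W},\ \ f\le e^{2\alpha d}f_U\big\}.
\]
Let $r_1=\sqrt d\,w/500$. The bound (\ref{goal}) follows at once from the next two lemmas. The first says that, on $G$, the early environment predicts $S_p$ within $r_1$. The second says that shear invariance forbids so precise a prediction.

\begin{lemma}\label{lower}
$Q_U(G,\ |S_p-S'_p|\le r_1)\ge Q(G)^2-Ce^{-2k}$.
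\end{lemma}

\begin{lemma}\label{upper}
$Q_U(G,\ |S_p-S'_p|\le r_1)\le Ce^{-k/20}$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{lower}:} Let $G'$ be the event $G$ for $\eta'$. By conditional independence and Jensen's inequality, $Q_U(G\cap G')\ge Q(G)^2$.

We extend $Q_U$ by two points $x,x'\in\R^d$. They are sampled, with independent extra randomness, from the kernel $Q(S_p\in\cdot\,|\cF_{(p,b]})$, evaluated at $\eta$ and at $\eta'$ respectively. Then $(\eta,S,x)$ has the law of $(\eta,S,S'_p)$ under $Q_{(p,b]}$. We apply Lemma \ref{pin} with the identity projection, $h=d$ and $\kappa=2k$. It shows that, on $G\cap G'$ and outside an event of probability $Ce^{-2k}$,
\claim{1}{\max(|x-S_p|,\ |x'-S'_p|)\le10^{-4}\sqrt d\,w.}
Let $\omega=(x-x')/|x-x'|$, or a fixed unit vector if $x=x'$. For a path $Y$, let
\[
T(Y)=\frac{Y_p-Y_s}{p-s}-\frac{Y_s-Y_a}{s-a},\qquad\text{and let}\quad B=\{Y\,;\,|\omega\cdot T(Y)|\ge16\sqrt{\alpha d}\,w/n\}.
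\]
We have $\omega\cdot T(Y)=\lan\gamma,Y\ran$, where $\gamma$ vanishes at $a$ and from time $p$ on, and $\|\gamma\|^2\le40/n$. We claim that
\claim{2}{Q_U[\mu(B)^\theta:G']=Q_U[\mu'(B)^\theta:G]\le4e^{-\alpha d}.}
The equality holds by symmetry. To prove the inequality, consider the law under which $\eta$ is sampled from $Q$, the fields of $\eta'$ outside $U$ are sampled independently from $P$, and $x,x'$ are sampled as before. With respect to this law, $Q_U$ has density $f'/f_U$, which is at most $e^{2\alpha d}$ on $G'$. Under this law, $\omega$ is a function of $(\eta_j)_{j>p}$ and of variables independent of $\eta$. Hence Lemma \ref{cap}a), applied conditionally on $\cF_{(p,b]}$, bounds the left-hand side of 2) by
\[
e^{2\alpha d}\cdot4\exp(-256\,\alpha d/80)\le4e^{-\alpha d}.
\]

By Lemma \ref{touch} for the window $(s,s']$, Lemma \ref{cap}b) and (\ref{exch}), the following holds on $G$, outside an event of probability $Ce^{-2k}$: the paths $S,S'$ are exchangeable at some $j$ with $s\le j\le s'$. Let $Y=S*_jS'$. Given $(\eta,\eta',x,x')$, the pair $(S,S')$ still has law $\mu\otimes\mu'$. So 2) and Lemma \ref{swap}a) show that $S\notin B$ and $Y\notin B$ on $G\cap G'$, outside a further event of probability $Ce^{-\alpha d}$.

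The path $Y$ agrees with $S$ at the times $a$ and $s$, and with $S'$ at time $p$. Thus $T(S)-T(Y)=(S_p-S'_p)/(p-s)$, and so
\claim{3}{\omega\cdot(S_p-S'_p)\le32\sqrt{\alpha d}\,w.}
Since $|x-x'|=\omega\cdot(x-x')$, we conclude from 1) and 3) that
\[
|S_p-S'_p|\le(32\sqrt\alpha+4\cdot10^{-4})\sqrt d\,w\le r_1 .
\]
\qed

\noindent{\bf Proof of Lemma \ref{upper}:} Put $y=S'_p$. Given $\cF_U$, this point is independent of $(\eta,S)$. We now extend $Q_U$ by an independent unit vector $\omega$ with the uniform distribution. We recall the standard bound on spherical caps: for $z\ne0$ and $u\ge0$, the probability that $\omega\cdot z\ge u$ is at most $\exp(-du^2/(2|z|^2))$.

Let $r_2=\sqrt k\,w/40$. Then $r_2\le r_1$ and $dr_2^2/r_1^2\ge156k$. Consider the random set of paths
\[
B=\{Y\,;\,|Y_p-y|\le3r_1,\ \ \omega\cdot(Y_p-y)\le-r_2/2\}.
\]
Averaging first over $\omega$, we get
\claim{1}{Q_U[\mu(B)]\le\exp\big(-dr_2^2/(72r_1^2)\big)\le e^{-2k}.}
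Let $\gamma$ vanish up to time $s'$, equal $r_2\omega$ at time $p$, vanish at time $b$, and be affine between these times. Then $\|\gamma\|^2\le40r_2^2/n=k/(40\theta)$. For fixed $\omega$, the shear preserves $P$ and fixes the fields at the times in $U$, which determine the conditional law of $y$. By Lemma \ref{basic}b),
\claim{2}{Q_U[\mu(B)]=Q_U\Big[\frac{\phi(Z^\gamma)}{\phi(Z)}\,\mu^\gamma(B+\gamma)\Big].}
We bound the right-hand side from below. Let
\[
B_0=\{Y\,;\,|Y_p-S_p|>r_1\ \text{ or }\ |\omega\cdot(Y_p-S_p)|>r_2/4\}.
\]
On $G\cap\{|S_p-y|\le r_1\}$, and outside an event of probability $Ce^{-k/20}$, we have
\claim{3}{\mu(B_0)\le e^{-k/(2\theta)},\qquad\mu[e^{\pm2\lan\gamma,\cdot\ran}]\le e^{k/(8\theta)},\qquad\omega\cdot(S_p-y)\le r_2/4.}
For the first inequality, we apply Lemma \ref{pin} twice, with all the fields shared and $\kappa=2k$. We use the identity projection with $h=d$, and the projection on $\omega$ with $h=2k$. This gives $Q_U[\mu(B_0)^{2\theta}:G]\le Ce^{-2k}$, and Markov's inequality applies. The second inequality follows in the same way from
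\[
Q_U\big[\mu[e^{\pm2\lan\gamma,\cdot\ran}]^\theta\big]\le2e^{k/20},
\]
which is a case of Lemma \ref{cap}a). The third follows from the bound on spherical caps.

Let $E$ be the event that $|S_p-y|\le r_1$ and 3) hold. On $E$, every $Y\notin B_0$ satisfies
\[
|Y_p-r_2\omega-y|\le3r_1,\qquad\omega\cdot(Y_p-r_2\omega-y)\le-r_2/2,
\]
that is, $Y\in B+\gamma$. Also, by Jensen's inequality,
\[
\mu[e^{\lan\gamma,\cdot\ran}]\ge\mu[e^{-2\lan\gamma,\cdot\ran}]^{-1/2}\ge e^{-k/(16\theta)}\qquad\text{on }E.
\]
This has two consequences on $E$. First, by the Schwarz inequality,
\[
\mu^\gamma(B_0)\le e^{k/(16\theta)}\,\mu(B_0)^{1/2}\,\mu[e^{2\lan\gamma,\cdot\ran}]^{1/2}\le e^{-k/(8\theta)}\le\tfrac12,
\]
so that $\mu^\gamma(B+\gamma)\ge1/2$. Second, by (\ref{shear}) and (\ref{phi}),
\[
\phi(Z^\gamma)/\phi(Z)\ge\exp(-k/8-k/40)\ge e^{-k}.
\]
Comparing 1) and 2), we obtain $Q_U(E)\le2e^{-k}$. Together with the bound on the exceptional event in 3), this proves the lemma. The proof of Proposition \ref{key} is complete. \qed

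{\small
\begin{thebibliography}{99}
\bibitem{AZ13} K.~S.~Alexander, N.~Zygouras: Subgaussian concentration and rates of convergence in directed polymers. Electron. J. Probab. 18 (2013), 1--28.
\bibitem{AOF14} S.~G.~Alves, T.~J.~Oliveira, S.~C.~Ferreira: Universality of fluctuations in the Kardar--Parisi--Zhang class in high dimensions and its upper critical dimension. arXiv:1405.0974.
\bibitem{AB26} S.~Armstrong, A.~Bou-Rabee: Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
\bibitem{BL19} Y.~Bakhtin, L.~Li: Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. Comm. Pure Appl. Math. 72 (2019), 536--619.
\bibitem{BSS26} R.~Basu, V.~Sidoravicius, A.~Sly: Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.
\bibitem{BC20} E.~Bates, S.~Chatterjee: The endpoint distribution of directed polymers. Ann. Probab. 48 (2020), 817--871.
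\bibitem{BK26} G.~Ben Arous, P.~Kivimae: Wandering exponents and the free energy of the high-dimensional elastic polymer. arXiv:2605.05631.
\bibitem{BKS03} I.~Benjamini, G.~Kalai, O.~Schramm: First passage percolation has sublinear distance variance. Ann. Probab. 31 (2003), 1970--1978.
\bibitem{BK85} J.~van den Berg, H.~Kesten: Inequalities with applications to percolation and reliability. J. Appl. Probab. 22 (1985), 556--569.
\bibitem{Bi04} M.~Birkner: A condition for weak disorder for directed polymers in random environment. Electron. Comm. Probab. 9 (2004), 22--25.
\bibitem{CH02} P.~Carmona, Y.~Hu: On the partition function of a directed polymer in a Gaussian random environment. Probab. Theory Related Fields 124 (2002), 431--457.
\bibitem{CGMMP98} C.~Castellano, A.~Gabrielli, M.~Marsili, M.~A.~Mu\~noz, L.~Pietronero: High dimensional behavior of the Kardar--Parisi--Zhang growth dynamics. arXiv:cond-mat/9809197.
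\bibitem{CSY03} F.~Comets, T.~Shiga, N.~Yoshida: Directed polymers in a random environment: path localization and strong disorder. Bernoulli 9 (2003), 705--723.
\bibitem{CY05} F.~Comets, N.~Yoshida: Brownian directed polymers in random environment. Comm. Math. Phys. 254 (2005), 257--287.
\bibitem{DG89} B.~Derrida, R.~B.~Griffiths: Directed polymers on disordered hierarchical lattices. Europhys. Lett. 8 (1989), 111--116.
\bibitem{Eh83} A.~Ehrhard: Sym\'etrisation dans l'espace de Gauss. Math. Scand. 53 (1983), 281--301.
\bibitem{JL24} S.~Junk, H.~Lacoin: Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.
\bibitem{JL25} S.~Junk, H.~Lacoin: Coincidence of critical points for directed polymers for general environments and random walks. arXiv:2502.04113.
\bibitem{KPZ86} M.~Kardar, G.~Parisi, Y.-C.~Zhang: Dynamic scaling of growing interfaces. Phys. Rev. Lett. 56 (1986), 889--892.
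\bibitem{KK89} J.~M.~Kim, J.~M.~Kosterlitz: Growth in a restricted solid-on-solid model. Phys. Rev. Lett. 62 (1989), 2289--2292.
\bibitem{LK97} M.~L\"assig, H.~Kinzelbach: Upper critical dimension of the Kardar--Parisi--Zhang equation. Phys. Rev. Lett. 78 (1997), 903--906.
\bibitem{Le01} M.~Ledoux: The Concentration of Measure Phenomenon. Amer. Math. Soc., 2001.
\bibitem{Me04} O.~Mejane: Upper bound of a volume exponent for directed polymers in a random environment. Ann. Inst. H. Poincar\'e Probab. Statist. 40 (2004), 299--308.
\bibitem{PV18} G.~Paouris, P.~Valettas: A Gaussian small deviation inequality for convex functions. Ann. Probab. 46 (2018), 1441--1454.
\bibitem{Pe00} M.~Petermann: Superdiffusivity of directed polymers in random environment. Ph.D. thesis, Universit\"at Z\"urich, 2000.
\bibitem{Pi82} L.~D.~Pitt: Positively correlated normal variables are associated. Ann. Probab. 10 (1982), 496--499.
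\bibitem{Se12} T.~Sepp\"al\"ainen: Scaling for a one-dimensional directed polymer with boundary conditions. Ann. Probab. 40 (2012), 19--73.
\bibitem{WK87} D.~E.~Wolf, J.~Kert\'esz: Surface width exponents for three- and four-dimensional Eden growth. Europhys. Lett. 4 (1987), 651--656.
\bibitem{Yo08} N.~Yoshida: Phase transitions for the growth rate of linear stochastic evolutions. J. Stat. Phys. 133 (2008), 1033--1058.
\bibitem{Yo10} N.~Yoshida: Localization for linear stochastic evolutions. J. Stat. Phys. 138 (2010), 598--618.
\end{thebibliography}
}

\end{document}
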